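\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\res}{\upharpoonright}
\newcommand{\asi}{\operatorname{asi}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ball}{\operatorname{ball}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bad}{\mathcal{E}}

\title{Matching Unbalanced Borel Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when one side $A$ of a bipartite graph can be matched by a Borel or local rule. If the degrees in $A$ exceed the degrees on the other side, we reduce this problem to the Lov\'asz Local Lemma with any prescribed polynomial criterion. As a consequence, a locally finite Borel bipartite graph of finite asymptotic separation index has a Borel matching covering $A$ whenever the finite subsets of $A$ expand by some factor $c>1$. This proves a conjecture of Bernshteyn, Bowen, and Weilacher. We also get a randomized distributed algorithm which finds a sinkless orientation of a hypergraph of bounded rank in $(\log\log n)^{O(1)}$ rounds whenever the minimum degree exceeds the rank. The proof runs an augmenting chain argument, of the kind used to orient measure preserving graphs, from a random partial matching.
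\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic Definitions and Background}

Hall's theorem says when one side of a locally finite bipartite graph can be matched into the other. How much room to spare do we need before the matching can be found definably?

\begin{dfn}
Let $G$ be a locally finite bipartite multigraph with parts $A$ and $B$. We say $G$ is \textbf{$c$-expanding} if $|N(S)|\geq c|S|$ for every finite $S\subseteq A$. We say $G$ has \textbf{type $(a,b)$} if all degrees in $A$ are at least $a$ and all degrees in $B$ are at most $b$. It is \textbf{unbalanced} if it has type $(a,b)$ for some $a>b$.
\end{dfn}

For example, Hall's condition says that $G$ is $1$-expanding, and a graph of type $(a,b)$ is $(a/b)$-expanding. Orientation problems are a special case. To orient a graph with outdegree at most $k$ is to match its edges into $k$ copies of its vertex set.

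Neither condition gives a Borel matching by itself. Laczkovich \cite{Lacz} found a Borel graph of type $(2,2)$ with no Borel matching covering $A$, and Marks's determinacy method \cite{Marks} gives examples of type $(a,2)$ for every $a$ (see \cite[Theorem 1.5]{BBW}). The following parameter, due to Conley, Jackson, Marks, Seward, and Tucker-Drob \cite{CJMST}, is the usual way to exclude examples of the second kind.

\begin{dfn}
The \textbf{asymptotic separation index} $\asi(G)$ of a locally finite Borel graph is the least $s$ such that, for every $r$, the vertices can be partitioned into Borel sets $U_0,\dots,U_s$ so that every component of each $G^r\res U_i$ is finite. If there is no such $s$, then $\asi(G)=\infty$.
\end{dfn}

Every locally finite Borel graph on a Polish space has index at most $1$ on a comeager set \cite{CJMST}, and Marks and Unger \cite{MU} showed that expansion by any $c>1$ gives a matching on a comeager set. Bernshteyn, Bowen, and Weilacher conjectured that the following has a positive answer.

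\begin{prb}[{\cite[Conjecture 1.12]{BBW}}]\label{prb:bbw}
Let $G$ be a locally finite Borel graph with a Borel bipartition $(A,B)$. If $\asi(G)<\infty$ and $G$ is $c$-expanding for some $c>1$, is there a Borel matching covering $A$?
\end{prb}

They proved this when $c$ exceeds a large absolute constant, and when $c\geq 2$ and $\asi(G)\leq 1$. They also handled graphs whose degrees in $B$ are at most $2$, and graphs of type $(a,b)$ with $a/b$ bounded away from $1$, bounded edge multiplicities, and $b$ large. Further, they reduced the conjecture to unbalanced multigraphs \cite[Theorems 1.11, 1.13, 1.14, 1.16]{BBW}.

The same gap appears in distributed computing, where matching an unbalanced graph is called \emph{hypergraph sinkless orientation}. Brandt, Maus, Narayanan, Schager, and Uitto \cite{BMNSU} solve it deterministically in $O(\log n)$ rounds for all fixed $a>b$, but their faster randomized algorithms need $a/b$ to be large.

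\subsection{Statement of Results}

We close both gaps.

\begin{thm}[See Theorem \ref{thm:borel}]\label{thm:introborel}
The answer to Problem \ref{prb:bbw} is yes.
\end{thm}

The examples of Laczkovich and Marks show that neither $c>1$ nor $\asi(G)<\infty$ can be dropped. Theorem \ref{thm:introborel} also determines the Borel orientation number of any graph of finite index to within $1$ (see Corollary \ref{cor:orient}).

\begin{thm}[See Theorem \ref{thm:local}]
For all fixed $a>b$, there is a randomized LOCAL algorithm which, with high probability, finds a matching covering $A$ in any $n$-vertex graph of type $(a,b)$ in $(\log\log n)^{O(1)}$ rounds.
\end{thm}

There is a lower bound of $\Omega(\log\log n)$ rounds \cite{BFH}. Both theorems come from one reduction to the Local Lemma (see Theorem \ref{thm:main}).

Our starting point is Thornton's argument for measurable orientations \cite[Theorem 2.4]{Thornton}, which builds on Lyons--Nazarov \cite{LN} and Elek--Lippner \cite{EL}. He flips chains running from overloaded to underloaded vertices. Slack in the density makes the overloaded set decay geometrically in the length of the shortest chain. This is enough almost everywhere, and it is enough everywhere when the decay beats the growth of the graph, as it does for subexponential growth.

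In an arbitrary graph, a rate like $(1-\eps)^n$ loses to the growth. Our observation is that the same slack forces random augmenting chains from one vertex to spread apart. If the current matching is suitably random, then $m$ such chains fail almost independently, and the rate is raised to the power $m/2$. For large $m$ this beats any exponential growth. The other ingredient is a local procedure which produces a suitably random matching (Proposition \ref{prop:dom}). Repairing the small clusters left over by a random choice is an idea of Beck \cite{Beck}. Other borrowed tools are credited where they appear.

\subsection{Notation}

We write $\ball(v,r)$ for the set of vertices within distance $r$ of $v$. The graph $G^r$ joins distinct vertices at distance at most $r$. Distances between edges are measured in the line graph. The length of a path is its number of edges.

Bipartitions of Borel graphs are always Borel. When we make a choice in a finite subgraph of a Borel graph, we take the least option with respect to a fixed Borel linear order. We use the Local Lemma \cite{ErdosLovasz} in this form: if finitely many events are determined by independent variables, each shares variables with at most $D$ others, and each has probability at most $1/(3(D+1))$, then some outcome avoids them all.

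\section{Augmenting Chains}

Until the end of Section \ref{sec:lll}, we fix an integer $a\geq 2$ and set $\eps=1/a$.

\begin{dfn}
An \textbf{$a$-weighted graph} is a simple bipartite graph with parts $A,B$, together with a function $w$ from its edges to the positive multiples of $\eps$, such that
\[\sum_{e\ni x}w(e)=1\quad (x\in A),\qquad \sum_{e\ni y}w(e)\leq 1-\eps\quad (y\in B).\]
\end{dfn}

In such a graph, $\eps\leq w(e)\leq 1-\eps$, all degrees are at most $a$, and $|\ball(v,r)|\leq a^{r+1}$. A multigraph of type $(a,b)$ with $b<a$ gives an $a$-weighted graph: keep $a$ edges at each vertex of $A$, and let $w$ be $\eps$ times the multiplicity.

The standard trick of cancelling cycles lets us raise the girth without changing $a$.

\begin{lem}\label{lem:girth}
For any $g$, every Borel $a$-weighted graph has a Borel spanning subgraph of girth greater than $g$ which is $a$-weighted by some Borel function.
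\end{lem}

\begin{proof}
The intersection graph on the cycles of length at most $g$ has bounded degree, so it has a finite Borel coloring \cite{KST}. Go through the colors in turn. For each cycle of the current color whose edges are all still present, alternately add and subtract $\eps$ around the cycle until some weight reaches $0$, and delete the edges of weight $0$. The sums at the vertices never change, no edge is ever added, and every short cycle loses an edge.
\end{proof}

Let $M$ be a matching in an $a$-weighted graph. A \textbf{source} is an unmatched vertex of $A$. The \textbf{chain} from a source $x_0$ is the following random sequence $x_0,y_1,x_1,y_2,\dots$. Given $x_j$, choose an edge $x_jy_{j+1}\notin M$ with probability proportional to $w$. If $y_{j+1}$ is unmatched, the chain ends at step $j+1$. Otherwise, $x_{j+1}$ is the partner of $y_{j+1}$.

A chain never backtracks, so it is a simple path while its length is less than the girth. Flipping such a path once it has ended matches its two endpoints and keeps its other vertices matched.

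The next lemma plays the part of the expansion estimate in \cite{Thornton}. It holds at every vertex and involves no measure.

\begin{lem}\label{lem:spread}
Start one chain at every source, and fix $y\in B$.
\begin{enumerate}
\item The expected number of chains with $y_j=y$ is at most $(1-\eps)^j$.
\item The expected total number of visits to $y$ is at most $1-\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
For $e\notin M$, let $\phi_j(e)$ be the expected number of chains with $x_{j-1}y_j=e$. If $e$ is incident to a source, then $\phi_1(e)=w(e)$ and $\phi_j(e)=0$ for $j>1$. Otherwise, the endpoint of $e$ in $A$ lies on an edge $f\in M$. Writing $y'$ for the endpoint of $f$ in $B$, we have $\phi_1(e)=0$ and
\[\phi_{j+1}(e)=\frac{w(e)}{1-w(f)}\sum_{e'\ni y',\, e'\neq f}\phi_j(e').\]
Also,
\[\sum_{e'\ni y',\,e'\neq f}w(e')\leq 1-\eps-w(f)\leq (1-\eps)(1-w(f)).\]
By induction on $j$, we get $\phi_j\leq (1-\eps)^{j-1}w$ and $\phi_1+\dots+\phi_j\leq w$. Now sum over the edges at $y$.
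\end{proof}

\begin{dfn}
For a source $x$, let $q_n(x)$ be the probability that $x_n$ is defined in the chain from $x$. For matched $x\in A$, let $q_n(x)=0$. Set
\[L(x)=\min\{n: q_n(x)\leq \eps\},\]
with $L(x)=\infty$ if there is no such $n$. So $L(x)\geq 1$ exactly when $x$ is a source.

Given an integer $R\geq 2$, the \textbf{zone} of a source $x$ is $\ball(x,2\min(L(x),R))$. A vertex is \textbf{congested} if it starts a simple path of length $R$ each of whose vertices lies in some zone.
\end{dfn}

\begin{prop}\label{prop:repair}
Suppose that the girth exceeds $2R$ and no vertex is congested. Then $L(x)<R$ for all $x\in A$. Let $Y$ be the union, over all sources $x$, of all possible chains from $x$ which end within $L(x)$ steps. Then every component $K$ of $Y$ has diameter less than $R$, contains each edge of $M$ that meets it, and has a matching covering $A\cap K$.
\end{prop}

Every source lies in $Y$, so replacing $M$ on each $K$ gives a matching covering $A$.

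\begin{proof}
If $L(x)\geq R$, then some chain from $x$ runs for $2(R-1)\geq R$ edges inside the zone of $x$, so $x$ is congested. Thus $L<R$ everywhere. Each chain used to define $Y$ stays in the zone of its source, so $K$ has diameter less than $R$. A chain which has ended contains every edge of $M$ that meets it, so the same holds for $K$.

Condition the chain from each source $x$ to end within $L(x)$ steps. This event has probability at least $1-\eps$. By Lemma \ref{lem:spread}(2), the expected number of conditioned chains through any vertex of $B$ is at most $1$. Let $\phi(e)$ be the expected number of conditioned chains through $e$, and put
\[u(e)=1-\phi(e)\quad (e\in M),\qquad u(e)=\phi(e)\quad (e\notin M).\]
Then $u\geq 0$. The sum of $u$ over the edges of $K$ at a vertex of $K$ is $1$ at each source and each matched vertex, and is at most $1$ at each unmatched vertex of $B$. So the finite graph $K$ satisfies Hall's condition.
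\end{proof}

\section{Random Matchings on Forests}

In this section $T$ is a finite $a$-weighted forest. We look for a local random matching of $T$ in which congestion is very unlikely. We first analyze an ideal matching which is not local, and then imitate it.

\subsection{The ideal matching}

Fix $0<\eta\leq \eps/2$, and define
\[z(e)=(1-\eta)w(e),\qquad s(v)=1-\sum_{e\ni v}z(e),\qquad \lambda(xy)=\frac{z(xy)(1-z(xy))}{s(x)s(y)}.\]
Then $s=\eta$ on $A$, $s\geq\eps$ on $B$, and $\eps/2\leq z\leq 1-\eps$. With $\Lambda=1/(\eta\eps)$, we have $1/\Lambda\leq\lambda\leq\Lambda$.

Root each component of $T$ and build a matching $M$ from the top down. A root $v$ takes an edge $f$ with probability $z(f)$, and no edge with probability $s(v)$. A vertex $v$ whose parent edge $e$ is not in $M$ takes a child edge $f$ with probability $z(f)/(1-z(e))$, and no edge with probability $s(v)/(1-z(e))$. Multiplying these out, the law $\mu$ of $M$ is
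\begin{equation}\label{eq:mu}
\mu(M)=\frac{\prod_v s(v)}{\prod_e (1-z(e))}\prod_{e\in M}\lambda(e).
\end{equation}
In particular, $\mu$ does not depend on the roots, and $\mu(e\in M)=z(e)$.

\begin{lem}\label{lem:decouple}
Let $T_1,\dots,T_k$ be vertex-disjoint subtrees of $T$, and let $F_i\geq 0$ be a function of the restriction of $M$ to $T_i$. Then
\[\E_\mu\prod_i F_i\leq \prod_i 2a\,\E_\mu F_i.\]
\end{lem}

\begin{proof}
Order the subtrees by increasing depth of their top vertices $v_i$. For $j<i$, the tree $T_j$ contains no descendant of $v_i$. Condition on all edges which are not below $v_i$. If $v_i$ is a root, this does not affect $F_i$. Otherwise, the conditional expectation of $F_i$ depends only on whether the parent edge of $v_i$ is in $M$. Both alternatives have probability at least $\eps/2$, so this expectation is at most $2a\,\E_\mu F_i$. Now induct on $k$.
\end{proof}

\begin{lem}\label{lem:moment}
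For all $x\in A$, $n\geq 0$, and $m\geq 1$,
\[\E_\mu\, q_n(x)^m\leq \eta\, m!\,(1-\eps)^{m\lfloor n/2\rfloor}.\]
\end{lem}

\begin{proof}
Root the component of $x$ at $x$. The probability that $x$ is a source is $\eta$, which settles the case $n\leq 1$. So let $j=\lfloor n/2\rfloor\geq 1$ and $\gamma=(1-\eps)^j$. Condition on the restriction of $M$ to $\ball(x,2j)$, and suppose $x$ is a source.

Let $\alpha_u$ be the probability that the chain from $x$ has $x_j=u$. Then $\sum_u\alpha_u\leq 1$, and $\alpha_u\leq\gamma$ by Lemma \ref{lem:spread}(1). When $\alpha_u>0$, let $X_u\in[0,1]$ be the probability, given $M$, that a chain which has reached $u$ goes on to reach some $x_{2j}$. We have
\[q_n(x)\leq q_{2j}(x)=\sum_u\alpha_uX_u.\]

The variables $X_u$ depend on disjoint subtrees and are conditionally independent. To bound their means, generate $M$ below $u$ as the chain advances. Each new vertex $y\in B$ is entered along an edge $e\notin M$, and it is unmatched with probability $s(y)/(1-z(e))\geq\eps$. So $\E X_u\leq\gamma$, and
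\[\E\Big(\sum_u\alpha_uX_u\Big)^m\leq\sum_{u_1,\dots,u_m}\alpha_{u_1}\cdots\alpha_{u_m}\gamma^{|\{u_1,\dots,u_m\}|}.\]
Given $u_1,\dots,u_{i-1}$, the choices of $u_i$ which repeat an earlier index contribute a factor of at most $(i-1)\gamma$, and the other choices contribute at most $\gamma$. So the sum is at most $m!\,\gamma^m$.
\end{proof}

\subsection{A local imitation}

For a set $I$ of edges, let $\nu_I$ be the law on matchings $M\subseteq I$ with $\nu_I(M)$ proportional to $\prod_{e\in M}\lambda(e)$. Write $p_I(f)=\nu_I(f\in M)$. By \eqref{eq:mu}, $\mu=\nu_{E(T)}$. If we condition $\nu_I$ on the presence or absence of some edges, the rest of the matching has law $\nu_J$ for some $J\subseteq I$.

Set $\kappa=1/(1+a\Lambda)$. The following lemma is proved by van den Berg's method of disagreement paths \cite{vdB}. Bounds like (3) also appear in \cite{CLV}.

\begin{lem}\label{lem:influence}
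Let $I$ and $J$ be sets of edges of $T$.
\begin{enumerate}
\item If $f\in I$, then $p_I(f)(1-p_I(f))\geq\kappa^3/\Lambda$.
\item If $I$ and $J$ agree within distance $t$ of $f$, then $|p_I(f)-p_J(f)|\leq 2(1-\kappa)^t$.
\item $\sum_f|p_I(f)-p_J(f)|\leq 3|I\triangle J|/\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
For $f\in I$, the probability $p_I(f)$ is $\lambda(f)$ times the probability that both endpoints of $f$ are unmatched. Summing over the edges at a vertex shows that, under any $\nu_I$, every vertex is unmatched with probability at least $\kappa$. Applying this twice gives $p_I(f)\geq\kappa^2/\Lambda$, and applying it once gives $1-p_I(f)\geq\kappa$. This proves (1).

Take independent $M\sim\nu_I$ and $M'\sim\nu_J$. Let $D_f$ be the path in $M\triangle M'$ which contains $f$, and let $D_f$ be empty if $f\notin M\triangle M'$. Given that $f\in M\sm M'$, or that $f\in M'\sm M$, explore $D_f$ from one end of $f$ by revealing edges of the two matchings alternately. At each step the path stops with conditional probability at least $\kappa$. So it continues for at least $j$ edges on that side with probability at most $(1-\kappa)^j$. In particular, $\E|D_f|\leq 3/\kappa$.

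When $D_f$ is nonempty and misses $I\triangle J$, we can exchange $M$ and $M'$ along it. This is a probability preserving involution which exchanges the events $f\in M\sm M'$ and $f\in M'\sm M$. Hence
\[|p_I(f)-p_J(f)|\leq\P\big(D_f\cap(I\triangle J)\neq\emptyset\big).\]
This gives (2). It also gives (3), since $f'\in D_f$ if and only if $f\in D_{f'}$.
\end{proof}

\begin{dfn}
Given positive integers $t$ and $Q$, the \textbf{sampler} decides the edges one at a time, in uniformly random order. An edge is \textbf{available} if it is undecided and not adjacent to an accepted edge. If the current edge $f$ is unavailable, it is rejected. Otherwise, let $J$ be the set of available edges within distance $t$ of $f$. We draw $u_f$ uniformly from $\{1,\dots,Q\}$, and accept $f$ if and only if $u_f\leq Q\,p_J(f)$. The output is the matching $M$ of accepted edges.
\end{dfn}

Sequential sampling from approximate marginals is a familiar technique; see \cite{FY} for the distributed setting. For fixed $t$ and large $T$, we cannot expect the output to be close to $\mu$ in total variation. The point of the next proposition is that the error in a pattern is controlled by the size of the pattern alone.

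\begin{prop}\label{prop:dom}
For every $\theta>1$ there are $t$ and $Q$, depending only on $a,\eta,\theta$, such that for all sets of edges $\sigma\subseteq\Sigma$, the output of the sampler satisfies
\[\P(M\cap\Sigma=\sigma)\leq\theta^{|\Sigma|}\,\mu(M\cap\Sigma=\sigma).\]
\end{prop}

\begin{proof}
Choose $t$ and $Q$ so that $\delta=2(1-\kappa)^t+1/Q$ satisfies
\[7a\Lambda\delta/\kappa^4\leq 1-1/\theta.\]
Let $\Pi$ be the event $M\cap\Sigma=\sigma$. At any stage of the sampler, let $h$ be the probability of $\Pi$ under $\mu$ conditioned on the decisions so far, and let $k$ be the number of undecided edges in $\Sigma$. The quantity $\theta^kh$ starts at $\theta^{|\Sigma|}\mu(\Pi)$ and ends as the indicator of $\Pi$. It suffices to show that it is a supermartingale.

Once $h=0$ it stays $0$, so suppose $h>0$. Let $I$ be the set of available edges. Given the decisions, the rest of a $\mu$-random matching has law $\nu_I$. For $f\in I$, write $p(f)=p_I(f)$, and let $p'(f)$ be the $\mu$-probability that $f\in M$ given the decisions and $\Pi$.

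\medskip
\emph{Claim 1:} $\sum_{f\in I}|p'(f)-p(f)|\leq 7ak/\kappa$.

Conditioning on $\Pi$ puts the edges of $\sigma\cap I$ into $M$ and leaves the law $\nu_J$. Here $J$ is $I$ without the edges of $\Sigma$ and without the edges adjacent to $\sigma\cap I$. So $|I\sm J|\leq 2ak$, and $p'=p_J$ except on at most $k$ edges. Now apply Lemma \ref{lem:influence}(3).

\medskip
\emph{Claim 2:} If the next edge to be decided is $f$, then the expected new value of $h$ is $(1+\xi_f)h$, where $\sum_f|\xi_f|\leq k(1-1/\theta)$.

If $f$ is unavailable, then $\xi_f=0$. Otherwise, abbreviate $p=p(f)$ and $p'=p'(f)$. By Lemma \ref{lem:influence}(2), $f$ is accepted with a probability $\tilde p$ satisfying $|\tilde p-p|\leq\delta$. Bayes' rule gives
\[1+\xi_f=\tilde p\,\frac{p'}{p}+(1-\tilde p)\frac{1-p'}{1-p}=1+\frac{(\tilde p-p)(p'-p)}{p(1-p)}.\]
By Claim 1 and Lemma \ref{lem:influence}(1), $\sum_f|\xi_f|\leq 7a\Lambda\delta k/\kappa^4$, as required.

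\medskip
The next edge is uniform among the undecided edges, and $k$ drops by one when it lies in $\Sigma$. So, with sums taken over undecided edges, the expected change in $\theta^kh$ is a positive multiple of
\[\sum_{f\notin\Sigma}\xi_f+\sum_{f\in\Sigma}\Big(\frac{1+\xi_f}{\theta}-1\Big)\leq\sum_f|\xi_f|-k\Big(1-\frac1\theta\Big)\leq 0.\qedhere\]
\end{proof}

We can now improve the geometric decay to any rate we like, at many sources simultaneously.

\begin{prop}\label{prop:sparse}
For every $\beta>0$ there are $\eta,t,Q$, depending only on $a$ and $\beta$, with the following property. If $x_1,\dots,x_k\in A$ and $\ell_1,\dots,\ell_k\geq 1$ are such that the sets $\ball(x_i,2\ell_i)$ are pairwise disjoint, then the output of the sampler satisfies
\[\P\big(L(x_i)\geq\ell_i\mbox{ for all }i\big)\leq\beta^{\ell_1+\dots+\ell_k}.\]
\end{prop}

\begin{proof}
Let $\theta=(1-\eps)^{-1/4}$, and choose $m\geq1$ with $\theta^{-m}\leq\beta$. Next choose $\eta\leq\eps/2$ with
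\[2a^{m+1}m!\,\theta^{a+2m}\,\eta\leq\beta.\]
Then take $t$ and $Q$ from Proposition \ref{prop:dom}. Put $n_i=\ell_i-1$. If $L(x_i)\geq\ell_i$, then $a\,q_{n_i}(x_i)>1$. So the probability in question is at most
\[a^{mk}\,\E\prod_i q_{n_i}(x_i)^m.\]

We can write $q_n(x)$ as a sum over the simple paths of length $2n$ from $x$. A path contributes a nonnegative coefficient, which depends only on $w$, times the indicator that $x$ is unmatched and that the even-numbered edges of the path are in $M$. So $\prod_iq_{n_i}(x_i)^m$ is a nonnegative combination of indicators of events $M\cap\Sigma=\sigma$ with $|\Sigma|\leq\sum_i(a+mn_i)$. Apply Proposition \ref{prop:dom} to each term, and then Lemmas \ref{lem:decouple} and \ref{lem:moment}. Our probability is at most
\[\prod_i a^m\cdot\theta^{a+mn_i}\cdot 2a\cdot\eta\,m!\,(1-\eps)^{m\lfloor n_i/2\rfloor}.\]
Since $(1-\eps)^{m\lfloor n/2\rfloor}\leq\theta^{-2m(n-1)}$, the $i$th factor is at most $\beta\,\theta^{-mn_i}\leq\beta^{\ell_i}$.
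\end{proof}

\begin{cor}\label{cor:congested}
For every $C\geq 1$ there are $\eta,t,Q$, depending only on $a$ and $C$, so that for all $R\geq 2$, any given vertex is congested for the output of the sampler with probability at most $a^{-CR}/3$.
\end{cor}

\begin{proof}
Use Proposition \ref{prop:sparse} with $\beta=(12a^{C+1})^{-26}$. Note that $a^3\sqrt\beta\leq 1/2$.

There are at most $a^R$ simple paths of length $R$ from the given vertex. Suppose one of them, $P$, is covered by zones. Go through the zones which meet $P$ in order of decreasing radius, keeping each one that is disjoint from those already kept. We get disjoint sets $\ball(x_i,2\ell_i)$, each meeting $P$, with $L(x_i)\geq\ell_i\geq 1$, such that the sets $\ball(x_i,6\ell_i)$ cover $P$. As $P$ is a geodesic, $\ball(x_i,6\ell_i)$ contains at most $13\ell_i$ of its vertices. So $\sum_i\ell_i\geq R/13$.

Any fixed family of this kind occurs with probability at most
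\[\beta^{\sum_i\ell_i}\leq\beta^{R/26}\prod_i\beta^{\ell_i/2}.\]
We can specify a family by giving each vertex $v$ of $P$ either nothing or a pair $(x,\ell)$ with $x\in\ball(v,2\ell)$. For each $\ell$ there are at most $a^{3\ell}$ choices of $x$. So the probability of congestion is at most
\[a^R\beta^{R/26}\Big(1+\sum_{\ell\geq1}\big(a^3\sqrt\beta\big)^\ell\Big)^{R+1}\leq 2\big(2a\beta^{1/26}\big)^R\leq\frac{a^{-CR}}3.\qedhere\]
\end{proof}

\section{Matchings via the Local Lemma}\label{sec:lll}

Let $H$ be an $a$-weighted graph of girth greater than $30R$. For a vertex $v$, let $T_v$ consist of $v$ and all edges whose endpoint in $A$ is within distance $10R$ of $v$. When $v\in A$, this includes the edges at $v$. Every vertex of $A$ in $T_v$ keeps all of its edges, so $T_v$ is a finite $a$-weighted forest. If the edges of $H$ carry labels, we call the rooted, weighted, and labeled forest $T_v$, with its bipartition, the \textbf{view} from $v$.

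\begin{thm}\label{thm:main}
For every $C\geq1$ there are an integer $R\geq2$, a finite set $\Omega$, and a class of \textbf{bad} views such that the following hold for every $a$-weighted graph $H$ of girth greater than $30R$.
\begin{enumerate}
\item If the edges are labeled independently and uniformly from $\Omega$, then the event $\bad_v$ that the view from $v$ is bad has probability at most $a^{-CR}$.
\item Any labeling with no bad views determines a matching which covers $A$. The edge of this matching at $v$ is computed from the view from $v$, by a rule which does not depend on $H$.
\end{enumerate}
\end{thm}

Each $\bad_v$ shares labels with at most $D$ other such events, where $D+1=a^{20R+1}$. Note that
\begin{equation}\label{eq:degree}
3(D+1)\leq a^{23R}.
\end{equation}
So by choosing $C$ we can meet any polynomial criterion for the Local Lemma.

\begin{proof}
Take $\eta,t,Q$ from Corollary \ref{cor:congested}. We will choose $R\geq t+1$, and then $N$. Let $\Omega=\{1,\dots,N\}\times\{1,\dots,Q\}$, and write the label of $f$ as $(\tau_f,u_f)$. We call $\tau_f$ the time of $f$. Set $j=\lceil R/(t+1)\rceil$. A \textbf{descent} is a sequence of edges with strictly decreasing times, in which consecutive edges are within distance $t+1$. The view from $v$ is bad if one of the following holds.
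\begin{enumerate}
\item[(a)] Two edges of $T_v$ have the same time.
\item[(b)] $T_v$ contains a descent of $j+1$ edges.
\item[(c)] The times in $T_v$ are distinct, and $v$ is congested in $T_v$ for the matching $M_v$ produced by running the sampler on $T_v$ in order of time, with the draws $u_f$.
\end{enumerate}

Given that the times are distinct, their order is uniform. So (c) has probability at most $a^{-CR}/3$ by Corollary \ref{cor:congested}. For (b) we use the counting argument of Nguyen and Onak \cite{NO}. The forest $T_v$ has at most $a^{10R+2}$ edges, and each step of a descent can be taken in at most $(2a)^{t+1}$ ways. So (b) has probability at most
\[a^{10R+2}(2a)^{(t+1)j}/j!.\]
With $t$ fixed, this decays faster than exponentially in $R$. Fix $R$ so that it is at most $a^{-CR}/3$. Finally, fix $N$ so that (a) has probability at most $a^{-CR}/3$. This proves (1).

Now suppose that no view is bad. Define $\lambda$ on $H$ by the same formula as before, and run the sampler on $H$ in $N$ stages, in order of time. By (a), edges with the same time are more than $t+1$ apart, so they can be decided simultaneously. Call the resulting matching $M$.

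\medskip
\emph{Claim:} $M$ and $M_v$ agree on all edges with an endpoint in $\ball(v,6R)$.

The decision at an edge depends only on the weights and labels within distance $t+1$, and on the earlier decisions within that distance. Let $e$ have an endpoint in $\ball(v,6R)$. A descent of $j+1$ edges starting at $e$ would lie in $T_v$, so by (b) there is none. Thus the decision at $e$ depends only on the weights and labels within distance $j(t+1)\leq 2R$ of $e$. All of these edges lie in $T_v$, so the two computations are the same.

\medskip
A zone which meets $\ball(v,R)$ has its source in $\ball(v,3R)$, and it is determined by the matching on $\ball(v,5R)$. By the claim and (c), no vertex of $H$ is congested for $M$. So Proposition \ref{prop:repair} applies.

In each component $K$ of $Y$, the edges have distinct times. Replace $M$ on $K$ by the matching covering $A\cap K$ which is lexicographically least with respect to time. The result covers $A$. Since $K$ has diameter less than $R$, the claim shows that the view from $v$ determines whether $v$ lies in some $K$, and if so determines $K$. This proves (2).
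\end{proof}

\section{Borel Matchings and Orientations}

The reduction of Problem \ref{prb:bbw} to the unbalanced case is due to Bernshteyn, Bowen, and Weilacher \cite[Theorem 1.13]{BBW}. We prove the form that we need. Parallel edges play no role, so we take $G$ to be simple.

\begin{lem}\label{lem:weights}
If $G$ is a locally finite bipartite Borel graph which is $c$-expanding for some $c>1$, and $\asi(G)<\infty$, then for some $a\geq 2$, $G$ has a Borel $a$-weighted spanning subgraph.
\end{lem}

\begin{proof}
Let $s=\asi(G)$. Choose positive integers $p>q$ with $p/q\leq c$, and then choose $m$ so that $a:=(m-s-1)p>mq$. Let $U_0,\dots,U_s$ witness $\asi(G)\leq s$ for $r=4m$. For $1\leq j\leq m$, put
\[A_j=\{x\in A:\dist(x,U_i)\notin\{2j-1,2j\}\mbox{ for all }i\}.\]
Each $x\in A$ lies in at least $m-s-1$ of these sets.

Let $K$ be a component of $G^2\res A_j$, and pick $i$ so that $K$ meets $U_i$. The function $\dist(\cdot,U_i)$ changes by at most $2$ along each edge of $G^2$, so it is at most $2j-2$ throughout $K$. The nearest points of $U_i$ to the members of $K$ then lie in a single component of $G^{4m}\res U_i$. Hence $K$ is finite.

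Apply Hall's theorem to $p$ copies of $K$ and $q$ copies of $N(K)$. This gives nonnegative integer weights on the edges meeting $K$, with total $p$ at each vertex of $K$ and total at most $q$ at each vertex of $B$. For fixed $j$, different components have no common neighbors. Summing over all $j$ and $K$, we get totals of at least $a$ on $A$ and at most $mq\leq a-1$ on $B$. Lower the weights until the totals on $A$ equal $a$, divide by $a$, and discard the edges of weight $0$.
\end{proof}

\begin{thm}\label{thm:borel}
If $G$ is a locally finite bipartite Borel graph which is $c$-expanding for some $c>1$, and $\asi(G)<\infty$, then $G$ has a Borel matching covering $A$.
\end{thm}

\begin{proof}
Let $s=\asi(G)$, and take $a$ from Lemma \ref{lem:weights}. Apply Theorem \ref{thm:main} with $C=23(s+1)+1$ to get $R$ and $\Omega$. By Lemma \ref{lem:girth}, $G$ has a Borel $a$-weighted spanning subgraph $H$ of girth greater than $30R$. It suffices to find a Borel labeling of $H$ with no bad views. We follow the argument of Fischer--Ghaffari \cite{FG}, which was brought to the Borel setting by Bernshteyn--Weilacher \cite{BW}.

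Let $U_0,\dots,U_s$ witness $\asi(G)\leq s$ for $r=20R$. At stage $i$ we label the edges of $H$ whose endpoint in $A$ lies in $U_i$. These edges fall into finite groups, one for each component of $G^{20R}\res U_i$, and each $\bad_v$ depends on at most one group.

Fix a group and label it at random. By Markov's inequality, the conditional probability of a given $\bad_v$ grows by a factor of more than $3(D+1)$ with probability at most $1/(3(D+1))$. By the Local Lemma, the group has a labeling for which this happens to no $\bad_v$. Use the least such labeling on each group.

After all $s+1$ stages, \eqref{eq:degree} shows that each $\bad_v$ has conditional probability at most $a^{23R(s+1)-CR}<1$. But every edge is now labeled, so no $\bad_v$ occurs.
\end{proof}

The Borel Schr\"oder--Bernstein argument gives a two-sided version.

\begin{cor}
Let $G$ be a locally finite bipartite Borel graph with $\asi(G)<\infty$. If the finite subsets of $A$ and the finite subsets of $B$ both expand by a factor $c>1$, then $G$ has a Borel perfect matching.
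\end{cor}

We also get a Borel counterpart of Thornton's bound for measure preserving graphs \cite[Corollary 2.6]{Thornton}, with no assumption on growth or regularity.

\begin{cor}\label{cor:orient}
Let $G$ be a locally finite Borel graph on $X$ with $\asi(G)<\infty$. Suppose each finite $S\subseteq X$ spans at most $\alpha|S|$ edges, where $\alpha>0$. Then $G$ has a Borel orientation with all outdegrees at most $\lfloor\alpha\rfloor+1$.
\end{cor}

\begin{proof}
Let $k=\lfloor\alpha\rfloor+1$. Let $A$ be the set of edges of $G$, let $B=X\times\{1,\dots,k\}$, and join each edge to all copies of its endpoints. This graph is $(k/\alpha)$-expanding. Sending each edge to its lesser endpoint, and each $(x,i)$ to $x$, gives a finite-to-one Borel map to $X$ which does not increase distances. Pulling back partitions shows that our graph has finite index. Take a Borel matching covering $A$, and direct each edge away from the endpoint to which it is matched.
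\end{proof}

The bound is sharp. A Borel forest of lines which cannot be directed has $\alpha=1$ and finite index, and it needs outdegree $2$.

\section{Complexity}

In the LOCAL model, the vertices of an $n$-vertex graph exchange messages with their neighbors in synchronous rounds, and the cost of an algorithm is the number of rounds. We use the following theorem of Fischer--Ghaffari \cite{FG} and Rozho\v n--Ghaffari \cite{RG}. There is an absolute constant $c_0$ such that, for each fixed $D$, Local Lemma instances with $n$ events, dependency degree at most $D$, and probabilities less than $(3(D+1))^{-c_0}$ can be solved with high probability in $(\log\log n)^{O(1)}$ rounds.

\begin{thm}\label{thm:local}
For all fixed $a>b$, there is a randomized LOCAL algorithm which, with high probability, finds a matching covering $A$ in any $n$-vertex graph of type $(a,b)$ in $(\log\log n)^{O(1)}$ rounds.
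\end{thm}

\begin{proof}
We may assume $a\geq2$. Each vertex of $A$ keeps $a$ of its edges, which gives an $a$-weighted graph. Apply Theorem \ref{thm:main} with $C=23c_0+1$. The coloring in the proof of Lemma \ref{lem:girth} can be found in $O(\log^*n)$ rounds \cite{Linial}, and the rest of that proof takes a bounded number of rounds. So we may assume that the girth exceeds $30R$.

By \eqref{eq:degree}, the events $\bad_v$ meet the criterion above, and one round on their dependency graph can be simulated in $O(R)$ rounds. Once we have a labeling with no bad views, each vertex reads off its edge of the matching in $O(R)$ further rounds.
\end{proof}

For $a>b\geq2$, this problem includes sinkless orientation of $a$-regular graphs. So it needs $\Omega(\log\log n)$ rounds with randomness \cite{BFH} and $\Omega(\log n)$ rounds without \cite{CKP}. Thus randomness gives a nearly exponential speedup for every such pair $a,b$.

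Our upper bound does not quite meet the lower bound. It would if the Local Lemma could be solved in $O(\log\log n)$ rounds, as Chang and Pettie conjecture \cite{CP}. Our constants also grow very quickly with $a$.

\begin{prb}
Can graphs of type $(a,a-1)$ be matched in $O(\log\log n)$ randomized rounds for each fixed $a$? Can they be matched in a number of rounds polynomial in $a$ and $\log\log n$?
\end{prb}

\end{document}
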